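# Sharp three-term mixing in quasirandom groups, and mixing of progressions of every length in finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the error term for progressions $(x,xg,xg^2)$ in $D$-quasirandom groups from $D^{-1/8}$ to $D^{-1/2}$. The new bound holds with $L^2$ norms, and in that form its exponent is optimal. We also prove that, for every $k$, the progressions $(x,xg,\dots,xg^{k-1})$ mix in all large finite quasisimple groups.

## 1. Results

All averages are uniform, and $\|f\|_2^2=\mathbb E|f|^2$. A finite group is *$D$-quasirandom* if its nontrivial irreducible representations have dimension at least $D$. Put
$$\Lambda_k(f_0,\dots,f_{k-1})=\mathbb E_{x,g}\prod_{i=0}^{k-1}f_i(xg^i).$$
Gowers [G2] asked whether $\Lambda_k$ must be close to $\prod_i\mathbb Ef_i$ when $D$ is large.

**Previous results.** Suppose $|f_i|\le1$.

- For $k=3$, Tao [T] obtained the error $O_n(q^{-\min(n-1,2)/8})$ in $\mathrm{SL}_n(\mathbb F_q)$. Peluse [P] obtained $O(D^{-1/24})$ in finite simple groups.
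- For $k=3$, Bhangale, Harsha and Roy [BHR] obtained $2^{1/4}D^{-1/8}$ in all $D$-quasirandom groups. This is the best bound I know of, and it is the one used in the recent paper [S].
- For $k\ge4$, the only mixing result I know of is Tao's [T]. It treats $k=4$ in $\mathrm{SL}_2(\mathbb F_q)$, with $g$ restricted to matrices diagonalisable over $\mathbb F_q$.

**Theorem 1.** *If $G$ is $D$-quasirandom and $f_0,f_1,f_2:G\to\mathbb C$, then*
$$\Big|\Lambda_3(f_0,f_1,f_2)-\prod_i\mathbb Ef_i\Big|\le \frac{2^{1/4}}{\sqrt D}\,\|f_0\|_2\|f_1\|_2\|f_2\|_2 .$$
*In particular, if the densities of three sets have product greater than $\sqrt2/D$, then their Cartesian product contains a progression. Both statements are optimal up to the constant.*

A group is *quasisimple* if it is perfect and is simple modulo its centre. Examples are the nonabelian simple groups and, with two exceptions, the groups $\mathrm{SL}_n(\mathbb F_q)$ with $n\ge2$.

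**Theorem 2.** *For every $k$ and $\varepsilon>0$ there is $N_0$ such that, for every finite quasisimple group $G$ with $|G|\ge N_0$ and all $f_i:G\to\mathbb C$ with $|f_i|\le1$,*
$$\mathbb E_g\Big|\mathbb E_x\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\mathbb Ef_i\Big|\le\varepsilon .$$

This answers Gowers's question for every length in all finite simple groups. It also proves the qualitative form of Tao's conjecture [T] that his theorem for $\mathrm{SL}_n(\mathbb F_q)$ extends to all $k$.

Theorem 2 gives no rate, and it relies on the classification of finite simple groups through three cited results. I do not settle $k\ge4$ for arbitrary quasirandom groups.

## 2. Proof of Theorem 1

We begin with two applications of Cauchy–Schwarz, as in [T, P, BHR]. The gain comes from evaluating the resulting average exactly.

Put $f=f_2-\mathbb Ef_2$. Substituting $a=x^{-1}$ and $b=xg$, the quantity to be bounded is $|\mathbb E_bf_1(b)\eta(b)|$, where
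$$\eta(b)=\mathbb E_af_0(a^{-1})f(bab).$$
Let $K(a,a')=\mathbb E_bf(bab)\overline{f(ba'b)}$. Cauchy–Schwarz gives $\|\eta\|_2^2\le\|f_0\|_2^2\|K\|_2$. It therefore suffices to prove $\|K\|_2^2\le2D^{-2}\|f\|_2^4$.

Set $\varphi(u,v)=|\mathbb E_xf(uxv)\overline{f(x)}|^2$. Then
$$\|K\|_2^2=\mathbb E_{b,c}\big|\mathbb E_af(bab)\overline{f(cac)}\big|^2=\mathbb E_{b,c}\,\varphi(bc^{-1},c^{-1}b)=\mathbb E_g\tilde\varphi(g,g),$$
where $\tilde\varphi$ is the average of $\varphi$ over independent conjugations of its two arguments.

The group $G\times G$ acts on $L^2(G)$ by $\pi(u,v)f(x)=f(u^{-1}xv)$, and
$$\varphi(u^{-1},v)=\big\langle(\pi\otimes\bar\pi)(u,v)(f\otimes\bar f),\,f\otimes\bar f\big\rangle .$$
For irreducible characters $\chi,\psi$ of $G$, let $c_{\chi\psi}\ge0$ be the squared norm of the $(\chi,\psi)$-isotypic component of $f\otimes\bar f$. These numbers sum to $\|f\|_2^4$. By Schur's lemma,
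$$\tilde\varphi(u,v)=\sum_{\chi,\psi}c_{\chi\psi}\frac{\overline{\chi(u)}\psi(v)}{\chi(1)\psi(1)}.$$
Character orthogonality now gives
$$\|K\|_2^2=\sum_\chi\frac{c_{\chi\chi}}{\chi(1)^2}\le c_{11}+D^{-2}\|f\|_2^4 .$$

Finally, $\pi$ is a sum of pairwise inequivalent irreducible representations, of dimensions $\chi(1)^2$. Let $f_\chi$ be the corresponding components of $f$. Schur orthogonality gives
$$c_{11}=\mathbb E_{u,v}\varphi(u,v)=\sum_{\chi\ne1}\frac{\|f_\chi\|_2^4}{\chi(1)^2}\le D^{-2}\|f\|_2^4 .$$
This proves the inequality. Applying it to indicator functions gives the statement about sets.

**Sharpness.** Take $G=\mathrm{SL}_2(\mathbb F_q)$ with $q\ge4$ even, so that $D=q-1$. Each value of the trace is taken $q^2+O(q)$ times. Let $B_1$ be the set of matrices of trace zero. These satisfy $b^2=1$. Let $B_0$ be the set of matrices whose trace lies in a fixed half of $\mathbb F_q$, and let $B_2=G\setminus B_0$.

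If $b=xg\in B_1$, then $xg^2=bx^{-1}b^{-1}$ has the same trace as $x$. So $B_0\times B_1\times B_2$ contains no progression, although the product of the densities is $(1/4+o(1))/D$. This shows that both statements are sharp up to the constant. ∎

For functions bounded by $1$, this places the optimal exponent of $D^{-1}$ in $[1/2,1]$. I do not determine it.

## 3. Preparations for Theorem 2

### 3.1 Facts about quasisimple groups

We use three published theorems. "Asymptotically uniform" refers to total variation distance as $|G|\to\infty$.

- **(F1)** For finite quasisimple $G$, $\sum_{\chi\ne1}\chi(1)^{-2}\to0$ as $|G|\to\infty$ (Liebeck–Shalev [LiS]). In particular, $G$ is $D$-quasirandom with $D\to\infty$.
- **(F2)** For fixed $n\ge1$, the word $b_1^nb_2^n$ is asymptotically uniform on nonabelian finite simple groups (Larsen–Shalev [LaS, Theorem 1.1]).
- **(F3)** Every element of a nonabelian finite simple group is a product of at most four involutions (Malcolm [M, Theorem 1]).

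**Lemma 3.** *On finite quasisimple groups, the commutator $[b_1,b_2]$ is asymptotically uniform. So is $b_1^nb_2^nb_3^nb_4^n$, for each fixed $n\ge1$.*

*Proof.* By Frobenius's formula the commutator has density $\sum_\chi\chi/\chi(1)$, so (F1) gives the first claim.

The product of independent random conjugates of $y$ and $y'$ has density $\sum_\chi\chi(y)\chi(y')\bar\chi/\chi(1)$. Let $\delta(y,y')\le2$ be its $L^1$ distance from uniform. For independent uniform $y,y'$ we have $\mathbb E\delta^2\le\sum_{\chi\ne1}\chi(1)^{-2}\to0$.

The function $\delta$ depends only on $y,y'$ modulo the centre. Also $|G/Z(G)|\to\infty$, because Schur multipliers are finite. By (F2), $\mathbb E\delta\to0$ still holds for $y=b_1^nb_2^n$ and $y'=b_3^nb_4^n$. These are independent and have conjugation-invariant laws, which gives the second claim. ∎

### 3.2 The ultraproduct

As in Bergelson–Tao [BT], we pass to an ultraproduct. Fix quasisimple groups $G_n$ with $|G_n|\to\infty$ and a nonprincipal ultrafilter. Let $\mathbf G$ and $A$ be the ultraproducts of the $G_n$ and of the cyclic groups $\mathbb Z/|G_n|\mathbb Z$. Then $g^t$ is defined for $g\in\mathbf G$ and $t\in A$. An *internal* map is an ultraproduct of maps. "Integer" always means ordinary integer.

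Each space $\mathbf G^i\times A^j$ carries its Loeb probability measure $\mu$. We use the following standard facts [K, BT].

- A bounded measurable function agrees almost everywhere (a.e.) with the standard part of a bounded internal function. Its integral is the ultralimit of the finite averages.
- Fubini's theorem holds.
- Internal maps that asymptotically preserve uniform measure preserve $\mu$.

Let $\hat A$ be the group of internal characters of $A$, written additively. The standard parts $e_\xi$, for $\xi\in\hat A$, are orthonormal. Multiplication by a positive integer is finite-to-one on $\hat A$.

We use the Gowers norms $U^d$ and the Gowers–Cauchy–Schwarz inequality [G1]. A bounded measurable function on $A$ has zero $U^2$ norm exactly when it is orthogonal to every $e_\xi$.

Since $D\to\infty$, two-term mixing [T, Lemma 1.3] gives, for bounded measurable $\phi,\psi$ on $\mathbf G$,
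$$\mathbb E_x\phi(x)\psi(xz)=\mathbb E_x\phi(x)\psi(zx)=\mathbb E\phi\,\mathbb E\psi\quad\text{for a.e. }z.\tag{1}$$

For real $f$ define
$$\|f\|_{[d]}^{2^d}=\mathbb E_{x,g}\big\|t\mapsto f(xg^t)\big\|_{U^d}^{2^d}=\mathbb E_{x,g}\,\mathbb E_{u\in A^d}\prod_{\omega\in\{0,1\}^d}f(xg^{\omega\cdot u}).$$
We use the same notation on finite groups. Since $xg^t=(xgx^{-1})^tx$, the *right cube* $(xg^{\omega\cdot u})_\omega$ and the *left cube* $(g^{\omega\cdot u}x)_\omega$ have the same law.

**Proposition 4.** *If $f:\mathbf G\to\mathbb R$ is bounded and measurable with mean zero, then $\|f\|_{[d]}=0$ for every $d\ge1$.*

### 3.3 Proposition 4 implies Theorem 2

We may assume $k\ge3$. We first show that, in any finite group, for real $|f_i|\le1$, any index $j$ and any large $w$,
$$|\Lambda_k(f_0,\dots,f_{k-1})|\le O_k(w^{-1/2^k})+O_{k,w}\big(\|f_j\|_{[k-1]}\big).\tag{2}$$
The argument is a simple case of the $W$-trick of Green and Tao [GT].

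Let $N=|G|$, and let $Q$ be the product of the primes $p\le w$ that divide $N$. On $\mathbb Z/N\mathbb Z$ put
$$\nu(s)=\prod_{p\mid N,\ p>w}\frac p{p-1}\,1_{p\nmid1+Qs}.$$
Then $\mathbb E\nu=1$, and $g\mapsto g^{1+Qs}$ permutes $G$ whenever $\nu(s)\ne0$. Writing $\phi_i(t)=f_i(xg^{t+i})$ and $c_i=iQ$, we obtain
$$\Lambda_k=\mathbb E_{x,g}\,\mathbb E_{s,t}\,\nu(s)\prod_i\phi_i(t+c_is).$$

The forms $s+\omega\cdot u$, for $\omega\in\{0,1\}^k$, are pairwise independent modulo each prime. By the Chinese remainder theorem, for every $J\subseteq\{0,1\}^k$,
$$\mathbb E_{s,u}\prod_{\omega\in J}\nu(s+\omega\cdot u)=\prod_{p\mid N,\ p>w}\big(1+O_k(p^{-2})\big).$$
Hence $\|\nu-1\|_{U^k}^{2^k}=O_k(1/w)$. Substitute $s=\sum_ls_l$ and $t\mapsto t-\sum_lc_ls_l$. The argument of $\phi_i$ then does not involve $s_i$. So $k$ applications of Cauchy–Schwarz show that replacing $\nu$ by $1$ costs at most $\|\nu-1\|_{U^k}$.

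For the remaining term, make the same substitution with $s_j$ omitted. Cauchy–Schwarz gives
$$\Big|\mathbb E_{s,t}\prod_i\phi_i(t+c_is)\Big|^{2^{k-1}}\le\mathbb E_t\,\mathbb E_{u_i\in B_i\ (i\ne j)}\prod_{\omega\in\{0,1\}^{k-1}}\phi_j(t+\omega\cdot u),$$
where the subgroup $B_i=\langle c_j-c_i\rangle$ has index at most $kQ$. Since $k-1\ge2$, the average with any one $u_i$ fixed is nonnegative. We may therefore enlarge the $B_i$ to $\mathbb Z/N\mathbb Z$ one at a time, losing a factor of at most $kQ$ each time. Averaging over $x,g$ and applying Hölder's inequality proves (2).

If Theorem 2 fails, form $\mathbf G$ from a sequence of counterexamples. By multilinearity, a contradiction follows once we show that $\mathbb E_x\prod_if_i(xg^i)=0$ for a.e. $g$ whenever the $f_i$ are real and some $f_j$ has mean zero.

By (2) and Proposition 4, $\Lambda_k$ vanishes on $\mathbf G$ whenever one of its arguments has mean zero. Put $f_i^z(x)=f_i(x)f_i(zx)$. By (1), $f_j^z$ has mean zero for a.e. $z$. Thus
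$$\mathbb E_g\Big(\mathbb E_x\prod_if_i(xg^i)\Big)^2=\mathbb E_z\Lambda_k(f_0^z,\dots,f_{k-1}^z)=0 .\qquad∎$$

The rest of the paper proves Proposition 4. Given a counterexample, we take Fourier frequencies of its derivatives along orbits $xb^t$. These frequencies satisfy additive relations along left cubes. From the relations we build a nonconstant function on $\mathbf G$ that is polynomial along many cyclic subgroups. Finally, we show that no such function exists.

## 4. A minimal counterexample

For a nontrivial irreducible representation $\rho$ of $G_n$ and fixed $l\ge1$, the operator $\mathbb E_g\rho(g^l)$ is a scalar. By Lemma 3 its fourth power tends to zero uniformly in $\rho$. Hence $\mathbb E_{x,g}f(x)f(xg^l)=0$ for mean-zero $f$ on $\mathbf G$. It follows that
$$\|f\|_{[1]}^2\le\mathbb E_{x,g}\Big(\frac1L\sum_{l=1}^Lf(xg^l)\Big)^2=\frac{\|f\|_2^2}L$$
for every $L$. This proves the case $d=1$.

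Suppose Proposition 4 fails, and let $d\ge2$ be minimal. Fix a real $f$ with $|f|\le1$, $\mathbb Ef=0$ and $\|f\|_{[d]}>0$. We may take $f$ to be the standard part of an internal function. Write
$$V=\{0,1\}^d,\qquad H=\mathbf G\times A^d,\qquad h_\omega=a^{\omega\cdot u}\ \text{ for }h=(a,u)\in H.$$

Minimality makes every proper subfamily of a cube independent. This device is familiar from the study of joinings; compare [H].

**Lemma 5.** *Let $J\subsetneq V$, and let $\phi_\omega:\mathbf G\to\mathbb C$ be bounded and measurable. Then for a.e. $h$,*
$$\mathbb E_x\prod_{\omega\in J}\phi_\omega(h_\omega x)=\prod_{\omega\in J}\mathbb E\phi_\omega .$$

*Proof.* We first prove the identity averaged over $h$, by induction on $|J|$. We may assume that the functions are real. Choose $\omega\in J$ adjacent to a vertex outside $J$, and group the vertices into edges parallel to that edge. Gowers–Cauchy–Schwarz in the other $d-1$ directions bounds the average by $O(\|\phi_\omega\|_{[d-1]})$. By minimality of $d$, we may therefore replace $\phi_\omega$ by its mean. This completes the induction.

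Now apply the averaged identity to the functions $\phi_\omega(x)\overline{\phi_\omega(xz)}$, average over $z$, and use (1). This gives
$$\mathbb E_h\Big|\mathbb E_x\prod_{\omega\in J}\phi_\omega(h_\omega x)\Big|^2=\prod_{\omega\in J}|\mathbb E\phi_\omega|^2.$$
So the variance in $h$ is zero. ∎

For $\theta=(b,v)\in\mathbf G\times A^{d-2}$ and bounded real $\phi$, define functions on $A$ by
$$\phi^\theta_x(t)=\prod_{\eta\in\{0,1\}^{d-2}}\phi(xb^{t+\eta\cdot v}).$$
Consider $\mathbb E_t\phi_x^\theta(t)$ as a function of $(x,\theta)$. Its first and second moments are averages over cubes of dimensions $d-2$ and $d-1$. Lemma 5 evaluates both, and shows that
$$\mathbb E_t\phi_x^\theta(t)=(\mathbb E\phi)^{2^{d-2}}\quad\text{for a.e. }(x,\theta).\tag{3}$$

Call $w:\mathbf G^i\times A^j\to\mathbf G$ a *monomial* if $w=a^\ell$, where $a$ is one of the $\mathbf G$-coordinates and $\ell$ is an affine form in the $A$-coordinates with integer coefficients. There are countably many monomials.

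**Lemma 6.** *There is $\theta$ such that the functions $F_x=f_x^\theta$ have the following properties.*

**(A)** *For all monomials $w_1,\dots,w_l$ on a common parameter space, and for a.e. $(p,x)$,*
$$\mathbb E_t\prod_jF_{w_j(p)x}(t)=\Big(\mathbb E_z\prod_jf(w_j(p)z)\Big)^{2^{d-2}}.$$

**(B)** *For a set of $x$ of positive measure, $\big\|\mathbb E_h\prod_{\omega\ne0}F_{h_\omega x}\big\|_{U^2}>0$.*

*Proof.* Apply (3) to $\phi(z)=\prod_jf(w_j(p)z)$. By Fubini, (A) holds for a.e. $\theta$.

For (B), put $\phi_h(x)=\prod_{\omega\ne0}f(h_\omega x)$ and $\mathcal D=\mathbb E_h\phi_h$. Then $\langle f,\mathcal D\rangle=\|f\|_{[d]}^{2^d}>0$. Gowers–Cauchy–Schwarz gives $\|\mathcal D\|_{[d]}\ge\|\mathcal D\|_2^2>0$.

Any bounded measurable family of real functions $\psi_h$ on $A$ satisfies
$$\|\mathbb E_h\psi_h\|_{U^{l+1}}^{2^{l+1}}\le\mathbb E_s\big\|\mathbb E_h\,\psi_h\,\psi_h(\cdot+s)\big\|_{U^l}^{2^l}.$$
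Indeed, the right side is the average of $\big(\mathbb E_t\prod_{\eta\in\{0,1\}^l}\psi_{h^\eta}(t+\eta\cdot v)\big)^2$ over $v\in A^l$ and independent copies $h^\eta$ of $h$. Moving the average over these copies inside the square gives the left side. (Compare the dual–difference interchange of [PP].)

Apply this inequality $d-2$ times, starting from $\psi_h(t)=\phi_h(xb^t)$. We obtain
$$0<\|\mathcal D\|_{[d]}^{2^d}\le\mathbb E_{x,\theta}\big\|\mathbb E_h(\phi_h)^\theta_x\big\|_{U^2}^4 .$$
So (B) holds for a set of $\theta$ of positive measure. ∎

Fix this $\theta$. By (A) and (1),
$$\langle F_x,F_{x'}\rangle=0\quad\text{for a.e. }(x,x').\tag{4}$$

## 5. Frequencies

Consider pairs $(\mathcal C,\Xi)$, where $\mathcal C$ is a countably generated $\sigma$-algebra of measurable subsets of $A$, and $\Xi$ is a countable group of internal maps $\mathbf G\to\hat A$. Let $\mathcal C_x$ be the $\sigma$-algebra generated by $\mathcal C$ and the characters $e_{\xi(x)}$, for $\xi\in\Xi$. Put
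$$F_x^\sharp=\mathbb E[F_x\mid\mathcal C_x],\qquad F_x^\flat=F_x-F_x^\sharp .$$
Martingale convergence provides versions that are jointly measurable in $(x,t)$. The same applies to the other conditional expectations below.

Choose the pair to maximise $\mathbb E_x\|F_x^\sharp\|_2^2$. The maximum is attained by the join of a maximising sequence. Then
$$\|F_x^\flat F_{x'}^\flat\|_{U^2}=0\quad\text{for a.e. }(x,x').\tag{5}$$
Otherwise we could fix $x'$ so that $F_x^\flat F_{x'}^\flat$ has a nonzero Fourier coefficient for a set of $x$ of positive measure. Taking the largest coefficient of an internal representative, we could choose its frequency $\xi(x)$ internally. Adjoining $F_{x'}^\flat$ to $\mathcal C$ and $\xi$ to $\Xi$ would then exceed the maximum.

Enlarging $\mathcal C$ does not change $F^\sharp$, by maximality. We enlarge it so that some countable subgroup $\Gamma_0\le\hat A$ has these properties:

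1. $\Gamma_0$ contains every value that a member of $\Xi$ takes with positive probability.
2. $\Gamma=\hat A/\Gamma_0$ is torsion-free.
3. $e_\xi$ is $\mathcal C$-measurable if $\xi\in\Gamma_0$, and is orthogonal to $L^2(\mathcal C)$ otherwise.

To arrange this, start with the countably many values in (1.) of this list and repeat the following steps. Add the countably many characters that are not orthogonal to $L^2(\mathcal C)$. Pass to the group they generate, and add every element that has a positive multiple in that group. Adjoin all these characters to $\mathcal C$. The union over countably many rounds has the required properties.

For $\sigma=\xi+\Gamma_0$ let $K_\sigma=e_\xi L^2(\mathcal C)$. These spaces are pairwise orthogonal. The projection onto $K_\sigma$ is $P_\sigma\psi=e_\xi\,\mathbb E[\bar e_\xi\psi\mid\mathcal C]$. Define
$$\Sigma(x)=\{\xi(x)+\Gamma_0:\xi\in\Xi\}\le\Gamma,\qquad F_{x,\sigma}=P_\sigma F_x .$$
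Then $|F_{x,\sigma}|\le1$, and
$$L^2(\mathcal C_x)=\bigoplus_{\sigma\in\Sigma(x)}K_\sigma,\qquad F_x^\sharp=\sum_{\sigma\in\Sigma(x)}F_{x,\sigma}.$$
Events involving elements of $\Sigma(x)$ will be measurable because $\Xi$ and $\Gamma_0$ are countable.

By (4), $\mathbb E_xc(x)F_x=0$ for every bounded measurable $c$. So any fixed $\psi\in L^2(A)$ is orthogonal to a.e. $F_x$. Since $K_0$ is separable,
$$F_{x,0}=0\quad\text{for a.e. }x.\tag{6}$$

**Lemma 7.** *For a.e. $(h,x)$ and every nonempty $J\subsetneq V$, the following hold.*

(a) *The sum $\sum_{\omega\in J}\Sigma(h_\omega x)$ is direct.*

(b) *For every $\sigma\in\Gamma$,*
$$P_\sigma\prod_{\omega\in J}F_{h_\omega x}=P_\sigma\prod_{\omega\in J}F^\sharp_{h_\omega x}.$$
*This function equals $\prod_{\omega\in J}F_{h_\omega x,\sigma_\omega}$ if $\sigma=\sum_{\omega\in J}\sigma_\omega$ with $\sigma_\omega\in\Sigma(h_\omega x)$. It is zero if $\sigma$ has no such representation.*

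*Proof.* (a) Fix $\xi_\omega\in\Xi$, $\gamma\in\Gamma_0$ and $\omega_0\in J$. There are countably many such choices. Let $B=\{x:\xi_{\omega_0}(x)\notin\Gamma_0\}$. Orthogonality of characters and Lemma 5 give
$$\Pr_{h,x}\Big[h_{\omega_0}x\in B,\ \sum_{\omega\in J}\xi_\omega(h_\omega x)=\gamma\Big]\le\mathbb E_t\big|\mathbb E_x1_B(x)e_{\xi_{\omega_0}(x)}(t)\big|.$$
The square of the right side is at most $\Pr[x,x'\in B,\ \xi_{\omega_0}(x)=\xi_{\omega_0}(x')]$. This is zero by the first property of $\Gamma_0$.

(b) Write $\square\psi=\psi(t)\overline{\psi(t+s)\psi(t+s')}\psi(t+s+s')$. Choose symbols $*_\omega\in\{\sharp,\flat\}$, not all $\sharp$, and a bounded $\mathcal C$-measurable $\psi$. Lemma 5 gives
$$\mathbb E_{h,x}\Big\|\psi\prod_{\omega\in J}F^{*_\omega}_{h_\omega x}\Big\|_{U^2}^4=\mathbb E_{t,s,s'}\ \square\psi\prod_{\omega\in J}\mathbb E_x\square F_x^{*_\omega}.$$
This vanishes, because by (5)
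$$\mathbb E_{t,s,s'}|\mathbb E_x\square F_x^\flat|^2=\mathbb E_{x,x'}\|F_x^\flat F_{x'}^\flat\|_{U^2}^4=0.$$
Let $\psi$ run through a countable dense set. We find that, almost surely, the product $\prod F^{*_\omega}_{h_\omega x}$ is orthogonal to every $K_\sigma$. This proves the first assertion.

For the second, expand the bounded factors $F^\sharp$ one at a time. Each product $\prod F_{h_\omega x,\sigma_\omega}$ lies in $K_{\sum\sigma_\omega}$, so the claim follows from (a). ∎

## 6. Matching the frequencies

The next lemma is what turns relations holding for some $x$ into relations holding for almost all $x$.

**Lemma 8.** *Let $\Phi_{p,x}(t)$ be bounded, real and jointly measurable, with $p$ in a Loeb space $\mathcal P$. Suppose that $\langle\Phi_{p,x},\Phi_{p',x}\rangle$ agrees a.e. with a function of $(p,p')$ alone. Then there is a measurable $M:\mathcal P\to\ell^2$ such that, for a.e. $x$ and every closed separable subspace $K\subset L^2(A)$,*
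$$\|P_K(\Phi_{p,x}-\Phi_{p',x})\|_2\le\|M(p)-M(p')\|\quad\text{for a.e. }(p,p').$$

*Proof.* Define $T_x:L^2(\mathcal P)\to L^2(A)$ by $T_x\phi=\mathbb E_p\phi(p)\Phi_{p,x}$. Bessel's inequality, applied for each $t$, shows that $T_x$ is Hilbert–Schmidt. By hypothesis, $T_x^*T_x$ is the same operator for a.e. $x$.

Let $s_j^2$ be its nonzero eigenvalues, with real orthonormal eigenfunctions $\phi_j$. Since $\sum s_j^2<\infty$, we may put $M(p)=(s_j\phi_j(p))_j$. We have $T_x\phi_j=s_j\psi_{j,x}$ with the $\psi_{j,x}$ orthonormal. For each $\psi\in L^2(A)$ and a.e. $p$,
$$\langle\psi,\Phi_{p,x}\rangle=(T_x^*\psi)(p)=\sum_js_j\phi_j(p)\langle\psi,\psi_{j,x}\rangle .$$
Apply this to a countable dense subset of $K$. It gives $P_K\Phi_{p,x}=P_K\sum_js_j\phi_j(p)\psi_{j,x}$ for a.e. $p$, and the inequality follows. ∎

A *solution* at $(h,x)$ is a tuple $(\sigma_\omega)_{\omega\in V}$ with $\sigma_\omega\in\Sigma(h_\omega x)$ and $\sum_\omega\sigma_\omega=0$. Its *weight* is $\|\prod_\omega F_{h_\omega x,\sigma_\omega}\|_1$. By Lemma 7(a), a solution is almost surely determined by any one of its entries.

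**Lemma 9.** *There are $r\ge1$, $\delta>0$, a set $O\subset H$ of positive measure, and measurably chosen $r$-element sets $\Sigma_\omega(x)\subset\Sigma(x)\setminus\{0\}$ with the following property. For every $h\in O$ and a.e. $x$, exactly $r$ solutions have weight at least $\delta$, and their $\omega$-entries are exactly the elements of $\Sigma_\omega(h_\omega x)$.*

The point is that the sets $\Sigma_\omega(x)$ do not depend on $h$.

*Proof.* For $\sigma\in\Sigma(x)$ put
$$\Phi^\omega_{h,x}=\prod_{\omega'\ne\omega}F_{h_{\omega'}h_\omega^{-1}x},\qquad\pi_\omega(h,x,\sigma)=\big\|F_{x,\sigma}\,P_{-\sigma}\Phi^\omega_{h,x}\big\|_1 .$$
By Cauchy–Schwarz, $\sum_\sigma\pi_\omega(h,x,\sigma)\le1$. Let $\kappa_{\omega,j}(h,x)\le1/j$ be the $j$-th largest of these numbers, padding with zeros.

By Lemma 7, $\pi_\omega(h,h_\omega x,\sigma)$ is the weight of the solution with $\omega$-entry $\sigma$, or zero if there is none. Hence
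$$\kappa_{0,j}(h,x)=\kappa_{\omega,j}(h,h_\omega x)\quad\text{a.e.}\tag{7}$$

*Some weights are positive.* By (B) and Lemma 7(b), the function $\mathbb E_h\prod_{\omega\ne0}F^\sharp_{h_\omega x}(t)$ is nonzero on a set of $(x,t)$ of positive measure. By Gowers–Cauchy–Schwarz, $x\mapsto F^\sharp_x(t)$ therefore has positive $[d]$-seminorm for a set of $t$ of positive measure. Using Lemma 7(b) again,
$$0<\mathbb E_t\big\|x\mapsto F_x^\sharp(t)\big\|_{[d]}^{2^d}=\mathbb E_{h,x}\mathbb E_t\prod_\omega F^\sharp_{h_\omega x}(t)\le\mathbb E_{h,x}\sum_\sigma\pi_0(h,x,\sigma).$$
So $\kappa_{0,1}$ is not a.e. zero.

*The weights vary continuously with $h$.* By (A), Lemma 8 applies to each family $\Phi^\omega$. Take $K=L^2(\mathcal C_x)$, and combine the resulting maps into one map $M:H\to\ell^2$. For a.e. $(h,h',x)$ and all $\omega,\sigma$,
$$|\pi_\omega(h,x,\sigma)-\pi_\omega(h',x,\sigma)|\le\|M(h)-M(h')\|.\tag{8}$$
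The same bound then holds for each $\kappa_{\omega,j}$.

Choose $h^*$ satisfying three conditions: $\kappa_{0,1}(h^*,\cdot)$ is not a.e. zero; (8) holds with $h'=h^*$ for a.e. $(h,x)$; and $M(h^*)$ lies in the support of the law of $M$. The first condition holds with positive probability and the other two hold almost surely. By the third, every set
$$O_\epsilon=\{h:\|M(h)-M(h^*)\|<\epsilon\}$$
has positive measure.

*The ordered weights do not depend on $x$.* Put $q_{\omega,j}(x)=\kappa_{\omega,j}(h^*,x)$. By (7) and (8), for a.e. $h\in O_\epsilon$ and a.e. $x$,
$$|q_{0,j}(x)-q_{\omega,j}(h_\omega x)|\le2\epsilon.$$
For $\omega\ne0$, apply Lemma 5 to $J=\{0,\omega\}$, which is proper since $d\ge2$. It gives
$$\operatorname{Var}q_{0,j}+\operatorname{Var}q_{\omega,j}+(\mathbb Eq_{0,j}-\mathbb Eq_{\omega,j})^2\le4\epsilon^2 .$$
As $\epsilon$ is arbitrary, $q_{\omega,j}$ equals a.e. a constant $q_j$ that is independent of $\omega$.

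We have $q_1>0$ and $q_j\to0$, so we may choose $r$ with $q_r>q_{r+1}$. Set
$$\epsilon=\frac{q_r-q_{r+1}}3,\qquad\delta=q_r-\epsilon,\qquad\Sigma_\omega(x)=\{\sigma:\pi_\omega(h^*,x,\sigma)\ge q_r\}.$$
For a.e. $x$ this set has $r$ elements, and by (6) it omits $0$. By (8), for a.e. $h\in O_\epsilon$ and a.e. $x$, it equals $\{\sigma:\pi_\omega(h,x,\sigma)\ge\delta\}$.

Remove a null set from $O_\epsilon$ so that this equality and Lemma 7 hold, for a.e. $x$, at every remaining $h$. The remaining set is $O$. ∎

Call a solution *heavy* if its weight is at least $\delta$. Let
$$X_\omega=\{(x,\sigma):\sigma\in\Sigma_\omega(x)\}.$$
We ignore subsets of $X_\omega$ that lie over null sets of $x$.

Let $\mathbf e_i$ be the $i$-th basis vector. Suppose $h=(a,u)\in O$ and $\omega_i=0$. Pairing the entries of each heavy solution at $\omega$ and $\omega+\mathbf e_i$ defines a bijection
$$\tau_{\omega,i}(h):X_\omega\to X_{\omega+\mathbf e_i},$$
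which lies over the map $x\mapsto a^{u_i}x$.

**Lemma 10.** *After replacing $O$ by a subset of positive measure, each $\tau_{\omega,i}(h)$ depends only on $(a,u_i)$.*

*Proof.* We treat one edge $(\omega,\omega+\mathbf e_i)$ at a time. Write $h=(a,u_i,z)$, where $z\in A^{d-1}$ lists the other coordinates of $u$. For fixed $(a,u_i)$ put
$$\Psi_{z,x}=\prod_{\omega'\ne\omega,\ \omega+\mathbf e_i}F_{h_{\omega'}h_\omega^{-1}x}.$$
For $\sigma\in\Sigma_\omega(x)$ and $\sigma'\in\Sigma_{\omega+\mathbf e_i}(a^{u_i}x)$, consider
$$\big\|F_{x,\sigma}\,F_{a^{u_i}x,\sigma'}\,P_{-\sigma-\sigma'}\Psi_{z,x}\big\|_1 .\tag{9}$$
By Lemma 7, this is the weight of the solution at $(h,h_\omega^{-1}x)$ with these two entries, or zero if there is none. For $h\in O$, the unique solution through $\sigma$ is heavy. So (9) is at least $\delta$ if $\tau_{\omega,i}(h)$ pairs $\sigma$ with $\sigma'$, and is zero otherwise.

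By (A), for a.e. $(a,u_i)$ we may apply Lemma 8 to $\Psi$, with $K=L^2(\mathcal C_x\vee\mathcal C_{a^{u_i}x})$. Call the resulting map $M'$. Replacing $z$ by $z'$ almost surely changes (9) by at most $\|M'(z)-M'(z')\|$. Hence, for a.e. pair $z,z'$ in the section of $O$ with $\|M'(z)-M'(z')\|<\delta$, the two bijections agree.

Countably many sets of diameter less than $\delta$ cover $\ell^2$. So whenever the section has positive measure, so does the set of such pairs.

It follows that a set of tuples $(a,u_i,z,z')$ of positive measure satisfies two conditions: both $(a,u_i,z)$ and $(a,u_i,z')$ lie in $O$, and their bijections agree. By Fubini, fix $z'$ for which the set of such $(a,u_i,z)$ has positive measure. Take this set as the new $O$. ∎

## 7. A polynomial function

Let $\mathbf 1=(1,\dots,1)\in V$ and $m=2d-1$. Since $\Gamma$ is torsion-free, it embeds in $\Gamma_{\mathbb Q}=\Gamma\otimes\mathbb Q$. Define
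$$S(x)=\sum_{\sigma\in\Sigma_{\mathbf 1}(x)}\sigma\otimes\sigma\ \in\ \Gamma_{\mathbb Q}\otimes\Gamma_{\mathbb Q}.$$

A rational linear relation among values of $S$, at points that are each uniformly distributed, is a measurable event. Indeed, its truth is determined by the lattice of integer relations among finitely many frequencies. Each such relation is measurable, and there are countably many lattices.

**Lemma 11.** *The function $S$ is not a.e. constant. There are an integer $W\ge1$ and a set $\Omega\subset\mathbf G$ of positive measure such that, for each $a\in\Omega$ and a.e. $x$, the map $n\mapsto S(a^{Wn}x)$ is a polynomial on $\mathbb Z$ of degree less than $m$.*

*Proof.* A $\mathbb Q$-linear functional $\lambda$ vanishes on $\Sigma_{\mathbf 1}(x)$ exactly when $(\lambda\otimes\lambda)S(x)=0$. So $S(x)$ determines the rational span of $\Sigma_{\mathbf 1}(x)$, which is countable. If $S$ were a.e. constant, some member of $\Xi$ would take a fixed value outside $\Gamma_0$ with positive probability. This contradicts the first property of $\Gamma_0$.

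Apply Poincaré recurrence successively to the shifts $u\mapsto u+\mathbf e_i$ on $H$. We obtain integers $n_1,\dots,n_d\ge1$ and a set of $(a,u)$ of positive measure such that
$$h^\epsilon=\Big(a,\ u+\sum_i\epsilon_in_i\mathbf e_i\Big)\in O\quad\text{for all }\epsilon\in\{0,1\}^d .$$
Put $W=r!\,n_1\cdots n_d$, and fix such a pair $(a,u)$.

Let $\Theta^\epsilon_\omega:X_0\to X_\omega$ be the bijection given by the heavy solutions for $h^\epsilon$. It is a composition of edge maps along an increasing path from $0$ to $\omega$. By Lemma 10, it depends only on those $\epsilon_i$ with $\omega_i=1$.

Let $\tau_i^0$ and $\tau_i^1$ be the values of $\tau_{\mathbf 1-\mathbf e_i,i}(h^\epsilon)$ for $\epsilon_i=0$ and $\epsilon_i=1$. Then $\rho_i=\tau_i^1(\tau_i^0)^{-1}$ is a bijection of $X_{\mathbf 1}$ lying over $x\mapsto a^{n_i}x$. Moreover,
$$\Theta_{\mathbf 1}^{\epsilon+\mathbf e_i}=\rho_i\Theta_{\mathbf 1}^\epsilon\quad\text{whenever }\epsilon_i=0 .$$
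Computing $\Theta_{\mathbf 1}^{\mathbf e_i+\mathbf e_j}$ in two ways shows that the $\rho_i$ commute.

Write $s(x,\sigma)=\sigma$. The entries of a solution sum to zero, so $\sum_\omega s\circ\Theta_\omega^\epsilon=0$ for every $\epsilon$. Take the alternating sum over $\epsilon$. All terms with $\omega\ne\mathbf 1$ cancel. Letting the $\rho_i$ act on functions by composition, we are left with
$$(\rho_1-1)\cdots(\rho_d-1)s=0\quad\text{on }X_{\mathbf 1}.\tag{10}$$

Put $L=n_1\cdots n_d$. The map $\rho_i^{L/n_i}\rho_j^{-L/n_j}$ lies over the identity. It permutes each $r$-element fibre, so its $r!$-th power is trivial. Therefore $\rho=\rho_i^{W/n_i}$ is independent of $i$.

Each $\rho_i-1$ divides $\rho-1$, so (10) gives $(\rho-1)^ds=0$. Thus $n\mapsto s(\rho^n(x,\sigma))$ is a polynomial of degree less than $d$. Since $\rho$ lies over $x\mapsto a^Wx$,
$$S(a^{Wn}x)=\sum_{\sigma\in\Sigma_{\mathbf 1}(x)}s(\rho^n(x,\sigma))^{\otimes2}$$
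is a polynomial of degree at most $2d-2$. The set $\Omega$ of all $a$ with this property is measurable, and it has positive measure by Fubini. ∎

## 8. The contradiction

We need a zero–one law.

**Lemma 12.** *Let $Y,B\subset\mathbf G$ be measurable with $\mu(B)>0$. Suppose that, for $b\in B$ and $y\in\mathbf G$, if $b^{Wn}y\in Y$ for infinitely many $n$ then $b^Wy\in Y$. Then $\mu(Y)\in\{0,1\}$. The same holds with multiplication on the right.*

*Proof.* By Poincaré recurrence, $Y$ is invariant up to a null set under $b^W$ for every $b\in B$. By Lemma 3 and (1), we can choose $b_1,\dots,b_4\in B$ so that $w=b_1^W\cdots b_4^W$ satisfies $\mu(Y\cap wY)=\mu(Y)^2$. Hence $\mu(Y)=\mu(Y)^2$. ∎

We apply this using the fact that a polynomial with values in a rational vector space vanishes identically if it has infinitely many zeros.

**Step 1: an ideal.** For $\alpha=\sum_wc_ww$ in the abstract group algebra $\mathbb Q[\mathbf G]$, let
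$$Y_\alpha=\Big\{y:\ \sum_wc_wS(ywx)=0\text{ for a.e. }x\Big\}.$$
For $a\in\Omega$ and any $y$, the expression $\sum_wc_wS(a^{Wn}ywx)$ is a polynomial in $n$ for a.e. $x$. Lemma 12 therefore gives $\mu(Y_\alpha)\in\{0,1\}$.

By translation invariance in $y$ and $x$, the set $I=\{\alpha:\mu(Y_\alpha)=1\}$ is a two-sided ideal. Put
$$R=\mathbb Q[\mathbf G]/I,\qquad\beta(X)=(X^W-1)^m,\qquad U=\{g\in\mathbf G:\beta(g)=0\text{ in }R\}.$$
The set $U$ is measurable by Fubini.

We have $S(yg^{Wn}x)=S((ygy^{-1})^{Wn}yx)$. So $y\in Y_{\beta(g)}$ whenever $ygy^{-1}\in\Omega$. This happens for a set of $(g,y)$ of positive measure. Hence $\mu(U)>0$.

**Step 2: $U=\mathbf G$.** For $b\in U$, the element
$$b^{Wn}=\sum_{j<m}\binom nj(b^W-1)^j$$
of $R$ is a polynomial in $n$. So $\beta(gb^{Wn})$ is a polynomial in $n$ for every $g$. Lemma 12 gives $\mu(U)=1$.

Now fix any $w\in\mathbf G$. By Lemma 3, we can choose $b_1,\dots,b_4\in U$ such that $wb_1^{Wn}\cdots b_4^{Wn}\in U$ for every $n\ge1$. The polynomial $\beta(wb_1^{Wn}\cdots b_4^{Wn})$ then vanishes identically. Setting $n=0$ gives $w\in U$.

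**Step 3: every group element is unipotent in $R$.** By Lemma 3, products of four $W$-th powers fill more than half of each large $G_n$. So every $w\in\mathbf G$ has the form $b_1^W\cdots b_8^W$.

By Step 2 there is $w(T)\in R[T]$ with $w(n)=b_1^{Wn}\cdots b_8^{Wn}$ for all $n$, and it satisfies $\beta(w(T))=0$. Write $\beta(X)=(X-1)^m\gamma(X)$, so that $\gamma(1)=W^m$. Since $w(0)=1$, the polynomial $\gamma(w(T))$ is invertible in $R[[T]]$. Therefore $(w(T)-1)^m=0$. Setting $T=1$ gives $(w-1)^m=0$.

**Step 4: $R$ is commutative.** Suppose $w^2$ is central in $\mathbf G$. By Step 3, $w=\exp(\tfrac12\log w^2)$ in $R$, and both series are finite. So $w$ is a polynomial in $w^2$, and is central in $R$. By (F3), every element of $\mathbf G$ is a product of a central element and at most four such elements $w$. Hence $R$ is commutative.

By Lemma 3, a.e. $w\in\mathbf G$ is a commutator, so $w-1\in I$ for a.e. $w$. Thus $S(ywx)=S(yx)$ for a.e. $(y,w,x)$. Fixing a suitable pair $(y,x)$ shows that $S$ is a.e. constant, contrary to Lemma 11.

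This proves Proposition 4, and with it Theorem 2. ∎

## References

[BHR] A. Bhangale, P. Harsha, S. Roy, *Mixing of 3-term progressions in quasirandom groups*, ITCS 2022; arXiv:2109.12627.

[BT] V. Bergelson, T. Tao, *Multiple recurrence in quasirandom groups*, Geom. Funct. Anal. 24 (2014); arXiv:1211.6372.

[G1] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001).

[G2] W. T. Gowers, *Quasirandom groups*, Combin. Probab. Comput. 17 (2008).

[GT] B. Green, T. Tao, *The primes contain arbitrarily long arithmetic progressions*, Ann. of Math. 167 (2008).

[H] B. Host, *Mixing of all orders and pairwise independent joinings of systems with singular spectrum*, Israel J. Math. 76 (1991).

[K] H. J. Keisler, *An infinitesimal approach to stochastic analysis*, Mem. Amer. Math. Soc. 48 (1984).

[LaS] M. Larsen, A. Shalev, *On the distribution of values of certain word maps*, Trans. Amer. Math. Soc. 368 (2016); arXiv:1308.1286.

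[LiS] M. W. Liebeck, A. Shalev, *Fuchsian groups, finite simple groups and representation varieties*, Invent. Math. 159 (2005).

[M] A. J. Malcolm, *The involution width of finite simple groups*, J. Algebra 493 (2018); arXiv:1611.06900.

[P] S. Peluse, *Mixing for three-term progressions in finite simple groups*, Math. Proc. Cambridge Philos. Soc. 165 (2018); arXiv:1612.07385.

[PP] S. Peluse, S. Prendiville, *Quantitative bounds in the nonlinear Roth theorem*, arXiv:1903.02592.

[S] L. Sabatini, *Progression-free sets in class 2 and arbitrary finite groups*, arXiv:2611.14464.

[T] T. Tao, *Mixing for progressions in non-abelian groups*, Forum Math. Sigma 1 (2013); arXiv:1212.2586.
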